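\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}

\title{Rounding Online Steiner Forest with Constant Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Online Steiner Forest, pairs of vertices of a weighted graph arrive one at a time, and edges must be bought irrevocably to connect them. The best competitive ratio for $k$ pairs is $\Theta(\log k)$ in the worst case. Much better ratios may be possible on a particular graph, under a known input distribution, or with advice. The natural way to exploit such information is to maintain a fractional solution, and one then has to round it online.

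We give a deterministic polynomial-time algorithm that rounds any growing fractional solution online and loses only an absolute constant factor. To our knowledge, the best previous loss was $O(\log k)$, even for Steiner Tree.

It follows that on \emph{every} graph the deterministic, randomized and fractional competitive ratios agree up to a constant. If a graph has a $\rho$-competitive algorithm for Steiner Forest (respectively, Steiner Tree), then it has a deterministic $O(\rho)$-competitive algorithm for network leasing (respectively, file allocation). The reductions known since the 1990s give $O(\rho^2)$. We also approximate the best online policy within a constant factor for any explicitly given distribution of request sequences.

The analysis charges dual balls of all scales to a single copy of the fractional solution. Inside each ball, the algorithm connects in advance the places where the fractional flow concentrates. Balls created later can then use only a small part of that flow, relative to their own size.
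\end{abstract}

\section{Introduction}

An instance of Online Steiner Forest consists of a known graph $G=(V,E,w)$ with positive edge weights and a sequence of requests $\{s_1,t_1\},\dots,\{s_k,t_k\}$. After each request, the algorithm must enlarge its edge set so that the two vertices are connected. Online Steiner Tree is the case in which all requests contain a common root. Imase and Waxman \cite{IW} proved that the competitive ratio for trees is $\Theta(\log k)$, and Berman and Coulston \cite{BC} matched this bound for forests.

The lower bound comes from one special family of graphs, and it leaves open what can be done on the graph actually at hand. The logarithm is unnecessary on outerplanar graphs \cite{Mat}, for instance. It may also be unnecessary when something is known about the future. In such situations it is often much easier to find a good \emph{fractional} online solution, because fractional solutions can be averaged and optimized by linear programming. This leads to the following question.

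\begin{quote}
\emph{Suppose that a fractional solution is revealed along with the requests, and that it only grows. Can an online algorithm maintain an integral solution of comparable cost?}
\end{quote}

Offline, a factor of 2 suffices \cite{GW}. Online, one can ignore the fractional solution and lose $O(\log k)$, and we know of no better bound. We show that a constant suffices.

\paragraph{Previous work on Steiner Forest.} Much of the work on this problem concerns the greedy algorithm. Awerbuch, Azar, and Bartal \cite{AAB} bounded its ratio by $O(\log^2k)$, using a separate packing of dual balls for each cost scale. Bamas, Drygala, and Maggiori \cite{BDM} let balls of different scales interact. They obtained $O(\log k\log\log k)$ on instances where greedy pays nearly the full distance of each pair. Gholami, Hajiaghayi, Hajiaghayi, and Jabbarzade \cite{GHHJ} recently proved that the ratio of greedy is $\Theta(\log k\log\log k)$. The worst-case questions about both the problem and the greedy algorithm are therefore settled. All these analyses charge the benchmark a logarithmic number of times, as they must when the benchmark is the offline optimum. We have to charge our benchmark only a constant number of times.

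\paragraph{Further related work.} Solving a relaxation online and then rounding it is a standard method in network design \cite{AAABN,BN}. Online rounding has been studied for covering and matching problems \cite{BS,NSW}. For stochastic Steiner Tree, there is a constant-factor LP rounding with two stages \cite{GRS}, and an approximation linear in the number of stages in general \cite{GPRS}.

Two classical problems are built on online Steiner problems. For \emph{file allocation}, Bartal, Fiat, and Rabani \cite{BFR} turn a deterministic $\rho$-competitive Steiner Tree algorithm for a graph into a randomized $O(\rho)$-competitive algorithm for that graph. They also show that file allocation is at least as hard as Steiner Tree on every graph. For \emph{network leasing}, also called multicommodity rent-or-buy, \cite{AAB} gives a similar randomized reduction to Steiner Forest. The deterministic versions of these reductions give $O(\rho^2)$ \cite{BBKTW,BCI}. Deterministic algorithms with logarithmic ratios are known for both problems \cite{ABF,Umb}, but their guarantees do not improve when $\rho$ is small.

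\subsection{Our results}

For $x\in\mathbb R^E_{\ge0}$ write $w(x)=\sum_e w(e)x_e$. We say that $x$ \emph{connects} $s$ and $t$ if the capacities $x$ support a unit flow from $s$ to $t$. An \emph{online fractional solution} is a sequence $x^1\le x^2\le\cdots$ in which $x^\tau$ is revealed with request $\tau$ and connects $s_\tau$ and $t_\tau$.

\begin{theorem}[Main theorem]\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time online algorithm with the following property. Given the requests and any online fractional solution, it maintains edge sets $F^1\subseteq F^2\subseteq\cdots$ such that, for every $\tau$, the set $F^\tau$ connects $s_\tau$ and $t_\tau$ and
\[
 w(F^\tau)\le C\cdot w(x^\tau).
\]
\end{theorem}

Since the algorithm is deterministic, both the requests and the fractional solution may depend on its past decisions. We have not tried to optimize $C$, which is large.

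All competitive ratios below are strict, meaning that no additive constant is allowed. Randomized algorithms face an oblivious adversary.

\begin{theorem}\label{thm:derand}
Suppose that Online Steiner Forest has a $\rho$-competitive randomized or fractional algorithm on a graph $G$. Then it has a deterministic $C\rho$-competitive algorithm on $G$. The same holds for Online Steiner Tree, and for either problem restricted to $k$ requests.
\end{theorem}

The next theorem removes the square from the deterministic reductions mentioned above. The two problems are defined in Section~\ref{sec:apps}.

\begin{theorem}\label{thm:lease}
Let $G$ be any graph.
\begin{enumerate}
\item[(a)] If Online Steiner Forest has a randomized $\rho$-competitive algorithm on $G$, then network leasing has a deterministic $O(\rho)$-competitive algorithm on $G$.
\item[(b)] If Online Steiner Tree has a randomized $\rho$-competitive algorithm on $G$ for every root, then file allocation has a deterministic $O(\rho)$-competitive algorithm on $G$.
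\end{enumerate}
\end{theorem}

By the converse reduction in \cite{BFR}, part (b) is tight up to a constant on every graph. Theorems \ref{thm:derand} and \ref{thm:lease} concern competitive ratios only. Their algorithms use the marginal probabilities of a randomized algorithm, which may be expensive to compute. Our last result gives two settings in which the fractional solution can be computed efficiently.

\begin{theorem}\label{thm:advice}
Each of the following is achieved by a deterministic polynomial-time algorithm for Online Steiner Forest.
\begin{enumerate}
\item[(a)] Suppose that the request sequence is drawn from a distribution given as an explicit list of sequences and their probabilities. Then the expected cost is at most $C$ times that of the best online algorithm for this distribution.
\item[(b)] Suppose that each request comes with at most $q$ suggested paths, where $q\ge2$. Then the cost is $O(\log q)$ times that of the cheapest edge set containing one suggested path of every request.
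\end{enumerate}
\end{theorem}

Part (a) allows arbitrary correlations between requests. The benchmark in part (b) may follow a different adviser for each request, in the spirit of \cite{AGKP}.

Subsection~\ref{sec:tech} describes the ideas. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, Section~\ref{sec:apps} derives the other theorems, and Section~\ref{sec:open} lists open questions.

\subsection{Our Techniques}\label{sec:tech}

\paragraph{Previous techniques.} Consider a ball of radius $\ell$ that contains $s$ at its center and excludes $t$. A fractional solution connecting the two vertices has mass at least $\ell$ in the ball, so the ball can pay for a purchase of cost $O(\ell)$. The algorithm of \cite{BC} keeps the balls of each radius essentially disjoint. Balls of different radii may still be nested, and the same mass is then charged at every scale.

An algorithm that ignores $x$ cannot avoid this. Suppose that $x$ is the hidden path in the lower bound of \cite{IW}. Then $x$ stops growing after the first request, while such an algorithm pays again at every scale. Buying a random path of the flow handles this example. In general, however, the flow may be spread out at small scales and concentrated at large ones, and the adversary may add mass wherever the algorithm has not been.

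\paragraph{Our new approach.} Whenever we charge a ball, we also buy an \emph{antenna}. This is a tree that passes near every smaller ball in which the current flow has mass at least $\theta$ times the radius, for a small constant $\theta$. Consider a component of size $\sigma$ that later appears inside the charged ball. If it is within distance $O(\sigma)$ of the antenna, we attach it. Otherwise we call it a \emph{guest}, and it covers at most $\theta\sigma$ of the charged mass. Hence
\begin{equation}\label{eq:idea}
 \ell\ \le\ (\text{mass that no later ball uses})+\theta\cdot(\text{total size of the guests}).
\end{equation}
Summed over all balls, the first term is at most $w(x)$. We show that the sizes of all relevant guests add up to $O(\sum\ell)$, with a constant that does not depend on $\theta$. For small $\theta$, the second term can then be moved to the left side. Charging a large ball to the small objects inside it is an idea we take from \cite{BDM}.

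Three points need care. First, the cost of an antenna grows with $1/\theta$, and it must not feed back into \eqref{eq:idea}. We therefore measure a component by a padded \emph{diameter}, which an antenna does not increase. This potential is a relative of the width of Gupta and Kumar \cite{GK}.

Second, in a forest a large ball may be created after the small ones it contains. We contract the old balls when measuring its radius. We also merge long chains of them, using a prize-collecting pruning in the style of \cite{GW}, so that the new ball stays close to its component in the original metric.

Third, an antenna can cost much more than $\ell$, because the flow may wind. We bound its cost by the same two quantities that appear in \eqref{eq:idea}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Subsections \ref{sec:def} and \ref{sec:alg} set up notation and describe the algorithm. Subsection~\ref{sec:prelim} bounds all purchases other than antennas in terms of one quantity $S$. Subsection~\ref{sec:guests} shows that $S=O(w(x))$, and Subsection~\ref{sec:antenna} bounds the antennas.

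\subsection{Problem definition and notation}\label{sec:def}

We may assume that $G$ is connected and that $s_\tau\ne t_\tau$ for all $\tau$. Let $n=|V|$ and $\eta=\min_e w(e)/(3n)$. It suffices to prove the bound after the last request, since the same proof applies to every prefix. Let $x$ be the last fractional solution. It supports a unit flow, so $n\eta\le w(x)/3$.

We regard each edge $e$ as an interval of length $w(e)$. A \emph{point} is a vertex or an interior point of an edge. We write $d$ for the shortest-path distance between points or sets of points, and $B(v,r)$ for the closed ball of radius $r$ around $v$. Let $\mu$ be the measure with density $x_e$ on each edge $e$. Its total mass is $w(x)$.

The algorithm maintains a partition of $V$ into \emph{clusters}. The vertices of each cluster are connected to one another by purchased edges. It also maintains a radius $h(v)$ for each vertex. Initially all clusters are singletons and all radii equal $\eta$. The \emph{level}, \emph{halo} and \emph{size} of a cluster $K$ are
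\[
 \ell(K)=\max_{v\in K}h(v),\qquad
 H(K)=\bigcup_{v\in K}B(v,h(v)),\qquad
 \sigma(K)=\max_{u,v\in K}\big(d(u,v)+2h(u)+2h(v)\big),
\]
where $u=v$ is allowed. Put $\gap(K,L)=d(H(K),H(L))$. We use the following inequalities without comment:
\[
 \sigma(K)\ge4\ell(K),\qquad \diam H(K)\le\sigma(K),\qquad d(K,L)\le\gap(K,L)+\ell(K)+\ell(L).
\]

\begin{definition}
Two distinct clusters $K,L$ \emph{conflict} if their halos intersect and
\[
 d(K,L)\le10\min\{\sigma(K),\sigma(L)\}.
\]
To \emph{resolve} the conflict is to buy a shortest path between $K$ and $L$ and merge the two clusters.
\end{definition}

Initially the halos are disjoint, so there are no conflicts. A purchased path may pass through vertices of other clusters. This does not change the partition.

\begin{lemma}\label{lem:size}
\begin{enumerate}
\item[(a)] For clusters $K_0,\dots,K_m$ and vertices $a\in K_0$, $b\in K_m$,
\[
 d(a,b)+2h(a)+2h(b)\le\sum_{i=0}^m\sigma(K_i)+\sum_{i=1}^m\gap(K_{i-1},K_i).
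\]
\item[(b)] If $H(K)$ meets $H(L)$, then $\sigma(K\cup L)\le\sigma(K)+\sigma(L)-\min\{\sigma(K),\sigma(L),d(K,L)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), put $a_0=a$ and $b_m=b$. Choose $b_{i-1}\in K_{i-1}$ and $a_i\in K_i$ with $d(b_{i-1},a_i)\le\gap(K_{i-1},K_i)+h(b_{i-1})+h(a_i)$. Add these inequalities to the inequalities $d(a_i,b_i)\le\sigma(K_i)-2h(a_i)-2h(b_i)$.

For (b), pairs of vertices within $K$ or within $L$ satisfy the bound. Choose $u\in K$ and $v\in L$ with $d(u,v)\le h(u)+h(v)$. For $a\in K$ and $b\in L$,
\[
 d(a,b)+2h(a)+2h(b)\le\sigma(K)-2h(u)+d(u,v)+\sigma(L)-2h(v)\le\sigma(K)+\sigma(L)-d(u,v).\qedhere
\]
\end{proof}

\subsection{The algorithm}\label{sec:alg}

Let $\theta=1/2500$. When a request arrives, the algorithm repeats the following \emph{step} until both endpoints are in the same cluster. At the start of each step, name the endpoints $s,t$ so that the cluster $K$ of $s$ has level at most that of the cluster of $t$. Put $\ell=\ell(K)$.

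\begin{enumerate}
\item \textbf{Explore.} Let $\cC$ consist of $K$ and all clusters of level less than $\ell$. Let $\pi(L)$ be the distance from $K$ to $L$ in the complete graph on $\cC$ with edge lengths $\gap(\cdot,\cdot)$. Let $\cT$ be a shortest-path tree, rooted at $K$, on the clusters with $\pi(L)\le\ell$. Define
\[
 \psi(p)=\min_{L\in\cC}\big(\pi(L)+d(H(L),p)\big),\qquad R=\{p:\psi(p)\le\ell\},\qquad A=R\setminus\bigcup_{L\in\cT}H(L).
\]
\item \textbf{Gather.} Among the subtrees $\cS$ of $\cT$ that contain $K$, choose one maximizing
\[
 \sum_{L\in\cS}\sigma(L)-\sum_{LL'\in E(\cS)}d(L,L').
\]
Buy a shortest path between $L$ and $L'$ for each edge $LL'$ of $\cS$. Merge the clusters of $\cS$ into one cluster $K^+$.
\item \textbf{Promote.} Set $h(v)=10\ell$ for all $v\in K^+$. If $K^+$ now conflicts with a cluster of level at least $\ell$, the step \emph{fails}. In that case resolve one such conflict, and then restore the old radii. Otherwise the step \emph{succeeds}.
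\item \textbf{Buy an antenna.} If the step succeeds, compute the vertex set $Q$ described below. Buy a minimum spanning tree, under $d$, on the vertices of $Q$ and one more node representing $K^+$. Merge $K^+$ with all clusters that meet $Q$.
\item \textbf{Clean up.} Resolve conflicts until none remain.
\end{enumerate}

The function $\psi$ is the distance from $H(K)$ after each halo of a cluster in $\cC$ is contracted to a point. It is 1-Lipschitz, and it equals $\pi(L)$ on $H(L)$ for $L\in\cC$. So if such a halo meets $R$, then $L\in\cT$ and $H(L)\subseteq R$.

\begin{lemma}\label{lem:near}
Every point of $R$ is within distance $6\ell$ of $K^+$. In a successful step, $t\notin R$.
\end{lemma}
\begin{proof}
Let $p\in R$, and let $L\in\cT$ attain the minimum defining $\psi(p)$. Let $L_0,L_1,\dots,L_m=L$ be the part of the tree path from $K$ to $L$ that starts at its last cluster in $\cS$. Put $\Sigma=\sum_{i\ge1}\sigma(L_i)$. Adding this path to $\cS$ does not increase the objective, so
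\[
 \Sigma\le\sum_{i\ge1}d(L_{i-1},L_i)\le\pi(L)+\ell(L_0)+2\sum_{i\ge1}\ell(L_i)\le2\ell+\Sigma/2 .
\]
Thus $\Sigma\le4\ell$, and $d(p,L_0)\le\ell(L_0)+\psi(p)+\Sigma\le6\ell$.

The cluster of $t$ has level at least $\ell$, so it was not gathered and its size is at least $4\ell$. If $t\in R$, it would conflict with the promoted cluster $K^+$.
\end{proof}

\paragraph{The set $Q$.} The current fractional solution gives a random $s$--$t$ path that uses each edge $e$ with probability at most $x_e$. Map this path to the space in which the halos of $\cC$ are contracted. (Intersecting halos become the same point.) Erase its loops, and stop it when $\psi$ first equals $\ell$, which happens by Lemma~\ref{lem:near}. Call the resulting random path $\gamma$. It consists of segments in $A$, and it visits each contracted point at most once.

Choose $u$ uniformly from $[0,\ell]$, and let $p$ be the first point of $\gamma$ with $\psi(p)=u$. For all but finitely many $u$, this point lies in $A$. Define a measure $\nu$ on $A$ by $\nu(B)=\ell\cdot\Pr[p\in B]$. For a fixed $\gamma$, the values $u$ with $p\in B\cap A$ belong to $\psi(\gamma\cap B\cap A)$. As $\psi$ is 1-Lipschitz, this set has Lebesgue measure at most $\len(\gamma\cap B\cap A)$, and also at most $\diam B$. Therefore
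\begin{equation}\label{eq:nu}
 \nu(A)=\ell,\qquad \nu\le\mu,\qquad \nu(B)\le\diam(B)\cdot\Pr[\gamma\text{ meets }B\cap A].
\end{equation}

Call a vertex $v$ \emph{heavy} if $\nu(B(v,r))\ge\theta r$ for some $r\in[\eta,\ell]$, and let $r(v)$ be the least such $r$. As in the filtering method \cite{LV}, scan the heavy vertices by increasing $r(v)$. Add $v$ to $Q$ if $B(v,r(v))$ is disjoint from the balls of the vertices already added. By construction and by \eqref{eq:nu}, the following hold.
\begin{enumerate}
\item[(Q1)] $\sum_{q\in Q}r(q)\le\ell/\theta$.
\item[(Q2)] For each $q\in Q$, the path $\gamma$ meets $B(q,r(q))\cap A$ with probability at least $\theta/2$.
\item[(Q3)] If $v\in V$, $r\in[\eta,\ell]$ and $\nu(B(v,r))\ge\theta r$, then $d(v,Q)\le2r$.
\end{enumerate}
Each $q\in Q$ is within distance $\ell$ of $R$, so it lies in the halo of the promoted cluster $K^+$.

\medskip
There are no conflicts at the start of a step. Hence every merge in a step involves the growing cluster that contains $K$. Moreover, every merge after the gathering joins two clusters whose halos intersect. Appendix~\ref{sec:time} shows that the algorithm terminates in polynomial time.

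\subsection{Preliminary results}\label{sec:prelim}

Number all the steps of the run consecutively, and use a subscript $j$ for the objects of step $j$. For a successful step, $K_j$ denotes the promoted cluster $K^+$, with radii $10\ell_j$. For any step, $M_j$ denotes the cluster containing $K$ when the step ends. Let $\Phi$ be the sum of the sizes of all current clusters. Define
\[
 S=\sum_{j\text{ successful}}\ell_j,\qquad \lambda_j=\sum_{L\in\cS_j}\ell(L),\qquad
 \delta_j=\Phi_{\text{before }j}-\Phi_{\text{after }j}+62\ell_j .
\]
Since $K\in\cS_j$, we have $\ell_j\le\lambda_j$.

\begin{lemma}\label{lem:budget}
We have $\delta_j\ge0$, and the purchases of step $j$ other than its antenna cost at most $5\lambda_j+10\delta_j$. Moreover,
\[
 \sum_j\lambda_j\le n\eta+10S,\qquad U:=\sum_j\delta_j+\Phi_{\mathrm{final}}\le66n\eta+620S .
\]
\end{lemma}
\begin{proof}
Take two vertices attaining $\sigma(K^+)$ before the promotion. Let the \emph{spine} be the union of the paths in $\cS_j$ from the root to their two clusters. Its gaps sum to at most $2\ell_j$ and its degrees are at most 3. So its edges cost at most $2\ell_j+3\lambda_j\le5\lambda_j$.

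Let $\Sigma$ be the total size of the clusters of $\cS_j$ off the spine. The spine is itself a candidate subtree, so the optimality of $\cS_j$ implies that the other edges cost at most $\Sigma$. By Lemma~\ref{lem:size}(a), gathering increases $\Phi$ by at most $2\ell_j-\Sigma$.

The promotion increases $\Phi$ by at most $40\ell_j$, and restoring radii does not increase it. By Lemma~\ref{lem:size}(b), no later merge increases $\Phi$, and resolving a conflict at cost $c$ decreases it by at least $c/10$. So $\Sigma$ plus one tenth of the cost of all conflicts is at most $\delta_j$. This proves the first sentence.

The sum of the levels of all clusters starts at $n\eta$, and only a successful promotion increases it, by $9\ell_j$. Gathering decreases it by $\lambda_j-\ell_j$, and a failure decreases it by a further $\ell_j$. The sum stays nonnegative, so $\sum_j\lambda_j-S\le n\eta+9S$. Finally, $U=4n\eta+62\sum_j\ell_j$ by telescoping.
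\end{proof}

The \emph{checkpoints} of a step are its start and, if it succeeds, the moment just after its promotion. The end of the run is also a checkpoint. Thus the end of every step is a checkpoint, and radii never decrease from one checkpoint to the next.

A cluster $X$ is \emph{inside} a cluster $Y$ if every $a\in X$ has some $v\in Y$ with $d(a,v)+h(a)<h(v)$. This relation is transitive. It implies $H(X)\subseteq H(Y)$, $\ell(X)<\ell(Y)$ and $d(a,v)+2h(a)\le2h(v)$. At a checkpoint of step $j$, we call a cluster \emph{absorbed} if it is inside another current cluster and both end up in $M_j$.

\begin{lemma}\label{lem:absorb}
The clusters absorbed at one checkpoint of step $j$ have total size at most $\delta_j$.
\end{lemma}
\begin{proof}
Consider the start of the step. Let $\cK$ be the set of clusters at that time whose union is $M_j$, taken with their radii at that time. We claim that any two members of $\cK$ are joined by a sequence of members of $\cK$ whose gaps sum to at most $22\ell_j$.

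Indeed, the halos of the promoted $K^+$ and of the members of $\cK\setminus\cS_j$ have a connected intersection graph. A simple path in this graph uses $K^+$ at most once. Replace that visit by a path in $\cS_j$. The gaps on entering and leaving $\cS_j$ are at most $10\ell_j$ each, and those within it sum to at most $2\ell_j$. This proves the claim.

Now take $a,b\in M_j$ and such a sequence between their clusters. Each absorbed cluster is inside an unabsorbed member of $\cK$, because levels strictly increase along the relation. Replace it by that member, which increases no gap, and then remove repetitions. If the cluster of $a$ was replaced, also replace $a$ by a vertex $v$ of the new cluster with $d(a,v)+2h(a)\le2h(v)$. Do the same for $b$. By Lemma~\ref{lem:size}(a), $d(a,b)+2h(a)+2h(b)$ is at most $22\ell_j$ plus the total size of the unabsorbed members of $\cK$. Passing to the final radii adds at most $40\ell_j$. Hence the absorbed clusters have total size at most $\sum_{L\in\cK}\sigma(L)-\sigma(M_j)+62\ell_j=\delta_j$.

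After a successful promotion, the same argument applies with all gaps zero and no further change of radii. It bounds the total size by the decrease of $\Phi$ during the rest of the step. This is at most $\delta_j$, since $\Phi$ has risen by at most $42\ell_j$ up to that checkpoint.
\end{proof}

\subsection{Charging the successful steps}\label{sec:guests}

A \emph{snapshot} is a cluster together with its radii at a checkpoint. A cluster that stays unchanged over several checkpoints counts as a single snapshot. We order the snapshots by size. Among those of equal size, one created later is considered larger, and remaining ties are broken arbitrarily.

\begin{definition}
A \emph{guest} of a successful step $i$ is a snapshot $X$, present at the end of step $i$ or later, such that
\[
 H(X)\cap R_i\ne\emptyset\qquad\text{and}\qquad 10\,\sigma(X)<d(X,K_i\cup Q_i).
\]
A guest is \emph{covered} if its halo is contained in the halo of a larger snapshot that is either a guest of $i$ or a member of $\cT_i$. Let $\cX_i$ be the set of guests of $i$ that are not covered. Let $\cN_i$ be the set of members of $\cT_i$ that end up in $M_i$. Put
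\[
 P_i=A_i\setminus\bigcup_{X\in\cX_i}H(X),\qquad m_i=\mu(P_i),\qquad g_i=\sum_{X\in\cX_i}\sigma(X).
\]
\end{definition}

\begin{lemma}\label{lem:guest}
Let $i$ be a successful step.
\begin{enumerate}
\item[(a)] Every guest $X$ of $i$ has $\sigma(X)<\ell_i$ and is inside $K_i$.
\item[(b)] The halo of any guest of $i$, and of any member of $\cT_i$, is contained in the halo of a member of $\cX_i\cup\cN_i$.
\item[(c)] The members of $\cN_i\setminus\cS_i$ have total size at most $\delta_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:near}, $10\sigma(X)<d(X,K_i)\le6\ell_i+\sigma(X)/4$, so $\sigma(X)<\ell_i$. Every $a\in X$ then satisfies $d(a,K_i)+h(a)\le6\ell_i+2\sigma(X)<10\ell_i$.

(b) Let $L\in\cT_i\setminus\cN_i$. It is still a cluster when the step ends, and it does not conflict with $M_i$. We have $H(L)\subseteq R_i\subseteq H(M_i)$ and $d(L,M_i)\le6\ell_i\le10\sigma(M_i)$. Hence $d(L,M_i)>10\sigma(L)$, and $L$ is a guest.

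Now, among the guests and the members of $\cT_i$ whose halos contain the given halo, take the largest. If it is a guest, it belongs to $\cX_i$. Otherwise it belongs to $\cN_i$.

(c) Such a cluster lies in $R_i$ and has level less than $\ell_i$, so it is inside $K_i$. It is therefore absorbed at the checkpoint after the promotion, and Lemma~\ref{lem:absorb} applies.
\end{proof}

The next lemma describes how two successful steps can interact. Either the later step contracts the earlier cluster, or the later cluster is small compared to their distance.

\begin{lemma}\label{lem:two}
Let $i<j$ be successful steps such that $H(K_i)$ meets $R_j$. Let $Y$ be the cluster containing $K_i$ at the start of step $j$. Then $Y\in\cT_j$ or $10\sigma(K_j)<d(K_j,K_i\cup Q_i)$.
\end{lemma}
\begin{proof}
The halo of $Y$ meets $R_j$. So if $Y\notin\cT_j$, then $Y\notin\cC_j$ and $\ell(Y)\ge\ell_j$. Since step $j$ succeeds, $Y$ does not conflict with $K_j$. Their halos intersect, and $d(K_j,Y)\le6\ell_j+\ell(Y)\le10\sigma(Y)$. Hence $d(K_j,Y)>10\sigma(K_j)$. It remains to note that $Y\supseteq K_i\cup Q_i$.
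\end{proof}

\begin{lemma}\label{lem:sums}
Summing over the successful steps, $\sum_i m_i\le w(x)$ and $\sum_i g_i\le2U$.
\end{lemma}
\begin{proof}
\emph{The sets $P_i$ are disjoint.} Suppose that $p\in P_i\cap P_j$ with $i<j$, and let $Y$ be as in Lemma~\ref{lem:two}. We have $p\in H(K_i)\subseteq H(Y)$ and $p\in A_j$, so $Y\notin\cT_j$. Also $p\in H(K_j)\cap R_i$. By Lemma~\ref{lem:two}, $K_j$ is a guest of $i$. By Lemma~\ref{lem:guest}(b), $p$ lies in the halo of a member of $\cX_i\cup\cN_i$. This contradicts $p\in P_i$, and the first inequality follows.

\emph{The families $\cX_i$ are disjoint.} Suppose that $X\in\cX_i\cap\cX_j$ with $i<j$. By Lemma~\ref{lem:guest}(a), $H(X)\subseteq H(K_i)\cap H(K_j)$, and $X$ has smaller size than both $K_i$ and $K_j$. In particular, $H(K_i)$ meets $R_j$ and $H(K_j)$ meets $R_i$. Apply Lemma~\ref{lem:two}. If $Y\in\cT_j$, then $X$ is covered by $Y$ as a guest of $j$. Otherwise $K_j$ is a guest of $i$, and $X$ is covered by $K_j$ as a guest of $i$. Both cases are contradictions.

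\emph{Every $X\in\cX_i$ is a final cluster or is absorbed.} Suppose that the snapshot $X$ disappears during a step $j$, where necessarily $j>i$. Then $M_j$ is a larger snapshot whose halo contains $H(X)$. Since $X$ is not covered, $M_j$ is not a guest of $i$. Thus $d(M_j,K_i\cup Q_i)\le10\sigma(M_j)$.

Let $Y'$ be the cluster containing $K_i\cup Q_i$ at the end of step $j$. Its halo also contains $H(X)$, and $d(M_j,Y')\le d(X,K_i)\le7\ell_i\le10\sigma(Y')$. If $Y'\ne M_j$, the two clusters would conflict. Hence $Y'=M_j$. At its last checkpoint, $X$ is inside the cluster containing $K_i$, by Lemma~\ref{lem:guest}(a). So $X$ is absorbed there.

Each step has at most two checkpoints. Lemma~\ref{lem:absorb} now gives $\sum_i g_i\le\Phi_{\mathrm{final}}+2\sum_j\delta_j\le2U$.
\end{proof}

We can now make \eqref{eq:idea} precise.

\begin{lemma}\label{lem:S}
$S\le3w(x)$.
\end{lemma}
\begin{proof}
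Let $X\in\cX_i$ and $v\in X$. Then $H(X)\subseteq B(v,\sigma(X))$ and $\eta\le\sigma(X)\le\ell_i$. No vertex of $Q_i$ is within distance $2\sigma(X)$ of $v$, so (Q3) gives $\nu_i(H(X))<\theta\sigma(X)$. By \eqref{eq:nu},
\[
 \ell_i=\nu_i(A_i)\le\nu_i(P_i)+\sum_{X\in\cX_i}\nu_i(H(X))\le m_i+\theta g_i .
\]
Sum over the successful steps and apply Lemmas \ref{lem:sums} and \ref{lem:budget}:
\[
 S\le w(x)+2\theta\,(66n\eta+620S)\le\tfrac32w(x)+\tfrac12S.\qedhere
\]
\end{proof}

\subsection{The cost of the antennas}\label{sec:antenna}

\begin{lemma}\label{lem:antenna}
The antenna of a successful step $i$ costs at most
\[
 \frac{4\ell_i}{\theta}+\frac8\theta\,\big(m_i+2g_i+2\lambda_i+\delta_i\big).
\]
\end{lemma}
\begin{proof}
We express the cost through moats around $Q_i$. A random path of the flow crosses many of these moats, and we bound the number that it can cross.

\emph{Moats.} For $z>0$, form a graph on the vertices of $Q_i$ and the node $K_i$ by joining nodes at distance at most $4z$. Let $\cJ_z$ be the set of its components that do not contain $K_i$. By Kruskal's algorithm, the antenna costs at most $4\int_0^\infty|\cJ_z|\,dz$. Call $J\in\cJ_z$ \emph{wide} if it contains a vertex $q$ with $r(q)<z$. By (Q1), the components that are not wide contribute at most $4\sum_q r(q)\le4\ell_i/\theta$.

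Let $f(p)=d(p,K_i\cup Q_i)$. For $J\in\cJ_z$, let $\partial_zJ=\{p:d(p,J)=z\}$. We have $f=z$ on $\partial_zJ$, and for a fixed $z$ these sets are more than $2z$ apart. A curve that starts in $K_i$ and comes within distance $z$ of $J$ must meet $\partial_zJ$.

\emph{Undoing the contraction.} For $X\in\cX_i$, put $N_X=\{p:d(p,H(X))\le\sigma(X)/2\}$. Fix an outcome of $\gamma$. We construct a set $Z\supseteq\gamma\cap A_i$ in which every point is joined to $K_i$ by a curve in $Z$, and which is contained in the union of
\begin{enumerate}
\item[(i)] the set $\gamma\cap P_i$,
\item[(ii)] the sets $N_X$ for $X\in\cX_i$, and
\item[(iii)] paths of total length at most $2\lambda_i+\delta_i$.
\end{enumerate}
The set $\gamma\cap A_i$ is contained in (i) and (ii). It remains to bridge the contracted points.

Suppose that $\gamma$ enters a contracted point at $p$ and leaves it at $p'$. For the first contracted point, take $p=s$. The points $p$ and $p'$ are linked by a sequence of halos of members of $\cT_i$ in which consecutive halos intersect. Using Lemma~\ref{lem:guest}(b), replace each of these by a containing halo of a member of $\cX_i\cup\cN_i$, and remove repetitions. We obtain points $p=p_0,\dots,p_m=p'$ and distinct clusters $Y_1,\dots,Y_m\in\cX_i\cup\cN_i$ with $p_{a-1},p_a\in H(Y_a)$.

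If $Y_a\in\cS_i$, join each of $p_{a-1}$ and $p_a$ to its nearest vertex of $Y_a\subseteq K_i$. This takes length at most $2\ell(Y_a)$. Otherwise join $p_{a-1}$ to $p_a$ by a shortest path. That path has length at most $\sigma(Y_a)$, and it lies in $N_{Y_a}$ if $Y_a\in\cX_i$.

A member of $\cN_i$ can be used only for the contracted point that contains its halo, and $\gamma$ visits that point at most once. By Lemma~\ref{lem:guest}(c), the paths added for members of $\cN_i$ have total length at most $2\lambda_i+\delta_i$. This completes the construction of $Z$.

\emph{Counting crossings.} Let $\kappa(z)$ be the number of $J\in\cJ_z$ such that $Z$ meets $\partial_zJ$. By (Q2), $\mathbb E[\kappa(z)]$ is at least $\theta/2$ times the number of wide components in $\cJ_z$.

The function $f$ is piecewise linear and 1-Lipschitz along edges. So for any union $I$ of intervals, $\int_0^\infty|\{p\in I:f(p)=z\}|\,dz\le\len(I)$. This bounds the contributions of (i) and (iii) to $\int\kappa(z)\,dz$ by their lengths.

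A set $N_X$ has diameter at most $2\sigma(X)$. Since $X$ is a guest, $f>9\sigma(X)$ on $N_X$. Hence for each $z$ the set $N_X$ meets at most one set $\partial_zJ$, and it does so only for $z$ in an interval of length $2\sigma(X)$. Altogether,
\[
 \int_0^\infty\kappa(z)\,dz\le\len(\gamma\cap P_i)+2g_i+2\lambda_i+\delta_i .
\]
Finally, $\mathbb E[\len(\gamma\cap P_i)]\le\mu(P_i)=m_i$. So the wide components contribute at most $4\cdot(2/\theta)(m_i+2g_i+2\lambda_i+\delta_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each request ends with its two endpoints in one cluster, so the solution is feasible. By Lemmas \ref{lem:budget}, \ref{lem:sums} and \ref{lem:S}, each of the sums $\sum\lambda_j$, $\sum\delta_j$, $\sum m_i$ and $\sum g_i$ is $O(w(x))$. By Lemmas \ref{lem:budget} and \ref{lem:antenna}, so is the total cost.
\end{proof}

\section{Proof of Theorems \ref{thm:derand}, \ref{thm:lease} and \ref{thm:advice}}\label{sec:apps}

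\begin{proof}[Proof of Theorem \ref{thm:derand}]
For a fractional algorithm, apply Theorem~\ref{thm:main} to its output. For a randomized algorithm, let $x^\tau_e$ be the probability that it owns $e$ after request $\tau$. This depends only on the first $\tau$ requests. It is an online fractional solution whose cost is the expected cost of the algorithm, so Theorem~\ref{thm:main} applies again.
\end{proof}

For Theorem~\ref{thm:lease} we must round solutions that connect a request only in part. Let $d_F$ denote the distance when the edges of $F$ have length zero. The following lemma feeds the algorithm's own decisions back into its input, which Theorem~\ref{thm:main} allows.

\begin{lemma}\label{lem:partial}
Suppose that request $\tau$ comes with nonnegative vectors $x^\tau\ge x^{\tau-1}$ and $y^\tau$ such that $x^\tau+y^\tau$ connects $s_\tau$ and $t_\tau$. A deterministic online algorithm maintains a growing edge set with
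\[
 w(F^\tau)\le2C\,w(x^\tau)\qquad\text{and}\qquad d_{F^\tau}(s_\tau,t_\tau)\le2C\,w(y^\tau).
\]
If all requests contain a common root, then $F^\tau$ is a connected subgraph containing the root.
\end{lemma}
\begin{proof}
\emph{Accept} request $\tau$ if $d_{F^{\tau-1}}(s_\tau,t_\tau)>2Cw(y^\tau)$. Let $\bar y^\tau$ be the sum of the vectors $y$ of the requests accepted up to time $\tau$. Pass each accepted request to the algorithm of Theorem~\ref{thm:main}, with the fractional solution $x^\tau+\bar y^\tau$, and ignore the other requests. The second inequality holds in both cases.

An accepted request increases $w(F)$ by more than $2Cw(y^\tau)$. Therefore
\[
 w(F^\tau)\le Cw(x^\tau)+Cw(\bar y^\tau)\le Cw(x^\tau)+w(F^\tau)/2,
\]
which gives the first inequality. For the last statement, every path bought during a request has its endpoints in a cluster that ends up containing both endpoints of the request.
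\end{proof}

In \emph{network leasing} there is a parameter $D\ge1$. An edge $e$ can be bought permanently for $Dw(e)$ or rented for one request for $w(e)$. Each request must be connected by bought and rented edges.

\begin{proof}[Proof of Theorem \ref{thm:lease}(a)]
We start from the sampling reduction of \cite{AAB}. Pass each request to the $\rho$-competitive algorithm independently with probability $1/D$, and let $\tilde F^\tau$ be its edge set. Let $x^\tau$ be the expected incidence vector of $\tilde F^\tau$. Let $y^\tau$ be the expected incidence vector of a cheapest set of additional edges that connects $s_\tau$ and $t_\tau$. Then $x^\tau+y^\tau$ connects $s_\tau$ and $t_\tau$.

Let $\mathrm{OPT}$ be the optimal leasing cost, and let $x$ be the last of the vectors $x^\tau$. The edges bought by the optimum, together with those it rents for sampled requests, connect all sampled requests. Their expected weight is at most $\mathrm{OPT}/D$. Thus $Dw(x)\le\rho\cdot\mathrm{OPT}$.

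If request $\tau$ is sampled, the algorithm pays at least $d_{\tilde F^{\tau-1}}(s_\tau,t_\tau)$. Hence
\[
 w(y^\tau)\le\mathbb E\big[d_{\tilde F^{\tau-1}}(s_\tau,t_\tau)\big]\le D\big(w(x^\tau)-w(x^{\tau-1})\big),
\]
and so $\sum_\tau w(y^\tau)\le Dw(x)$. Now buy the edges given by Lemma~\ref{lem:partial}, and rent a cheapest completion for each request. The total cost is at most $4C\rho\cdot\mathrm{OPT}$.
\end{proof}

If all requests contain a common root, this proof needs only a Steiner Tree algorithm.

In \emph{file allocation}, a file of integer size $D\ge1$ is stored at a nonempty set of vertices, initially a single one. A read at $v$ costs the distance from $v$ to the nearest copy. A write at $v$ costs the weight of a minimum Steiner tree on $v$ and all copies. After serving a request, the algorithm may delete copies for free, and it may copy the file from $u$ to $v$ at cost $D\,d(u,v)$.

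\begin{proof}[Proof of Theorem \ref{thm:lease}(b)]
Divide the requests into phases, each ending with its $D$-th write. The last phase may be incomplete. Let $W_p$ be the multiset of locations of the writes in phase $p$. The algorithm starts phase $p$ with a single copy, at a vertex $z_p$. It runs a new instance of the rooted leasing algorithm, with root $z_p$, on the reads of the phase. It keeps a copy at every vertex of the bought subgraph $F$, which is connected. At the end of the phase it keeps only one copy, moved as in \cite{ABF} to a vertex $z_{p+1}$ minimizing $\sum_{v\in W_p}d(v,z_{p+1})$.

Let $L_p$ be the optimal leasing cost for the reads of phase $p$, and let $\Delta_p=\sum_{v\in W_p}d(v,z_p)$. Copying along $F$ costs at most $Dw(F)$. The reads cost at most the rent plus $w(F)$, where the extra term accounts for serving a read before the purchase it causes. The writes cost at most $Dw(F)+\Delta_p$. The final move costs $D\,d(z_p,z_{p+1})\le2\Delta_p$. So the phase costs at most $O(\rho)L_p+3\Delta_p$.

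Add a phase 0 consisting of $D$ free writes at the initial location $z_1$. Let $O_p$ be the cost of an optimal offline solution during phases $p-1$ and $p$. It suffices to show that $L_p\le4O_p$ and $\Delta_p\le4O_p$.

For a write $u\in W_{p-1}$, let $T_u$ consist of the tree that the optimum uses for this write and all paths along which it copies the file from then until the end of phase $p$. The subgraph $T_u$ is connected. It contains $u$ and every copy that the optimum holds in phase $p$. Since $|W_{p-1}|=D$, we have $\sum_u w(T_u)\le O_p$.

Any two of these subgraphs intersect, so $d(u,u')\le w(T_u)+w(T_{u'})$. Averaging over $u'$ and using the choice of $z_p$ gives $\sum_u d(u,z_p)\le2O_p$. Hence for some $u$, the union $T$ of $T_u$ and a shortest path from $u$ to $z_p$ has $Dw(T)\le3O_p$. The distance from any request of phase $p$ to $T$ is at most what the optimum pays for that request. Buying $T$ therefore shows that $L_p\le4O_p$, and likewise $\Delta_p\le Dw(T)+O_p\le4O_p$.
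\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:advice}]
(a) Write a linear program with a vector $x^\omega\ge0$ for each prefix $\omega$ of a listed sequence. Require that $x^\omega$ connect the last request of $\omega$, and that $x^\omega\le x^{\omega'}$ when $\omega'$ extends $\omega$. Minimize the expected cost of the vector of the whole sequence. With flow variables, this program has polynomial size. The marginal probabilities of any online algorithm are feasible for it. Solve the program, and apply Theorem~\ref{thm:main} along the sequence that actually occurs.

(b) We use the following result \cite{BN}. Suppose that constraints $\sum_{e\in I}x_e\ge1$ with $|I|\le q$ arrive online. Then a deterministic polynomial-time algorithm maintains a nondecreasing feasible vector $x\in[0,1]^E$ whose cost is $O(\log q)$ times the optimum.

While $2x$ does not connect the current request, find a cut of $x$-capacity less than $1/2$ separating its endpoints. Choose one edge of this cut from each suggested path, and add the constraint for these edges. Each constraint increases $\sum_ex_e$ by at least $1/2$, so there are at most $2|E|$ constraints in total. The benchmark satisfies all of them. Apply Theorem~\ref{thm:main} to $2x$.
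\end{proof}

\section{Open Problems and Future Directions}\label{sec:open}

Theorem~\ref{thm:main} compares total costs up to each time. It does not bound what is spent at time $\tau$ by a multiple of $w(x^\tau-x^{\tau-1})$. A randomized rounding with that stronger guarantee, in expectation, would extend Theorem~\ref{thm:advice}(a) to multistage models in which prices rise over time. Our proof does not give it, because a step may be charged to mass that arrived much earlier.

Theorem~\ref{thm:derand} leaves each graph with one competitive ratio for trees and one for forests, up to constants. We do not know whether these two are always within a constant of each other, or whether either can be approximated efficiently from the graph.

Finally, one may ask for online rounding in survivable network design, where a request asks for several edge-disjoint paths. Our analysis merges two clusters as soon as one path joins them, so higher connectivity appears to need a different argument.

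\appendix
\section{Deferred proofs}\label{sec:time}

We prove that the algorithm of Subsection~\ref{sec:alg} runs in polynomial time. A failed step reduces the number of clusters, so fewer than $n$ steps fail. A successful step multiplies $h(s)$ by at least 10. By Lemma~\ref{lem:near} it has $\ell<\psi(t)\le d(s,t)$, so the new radius is less than $10w(E)$. Hence at most $n\log_{10}(10w(E)/\eta)$ steps succeed.

Within a step, the subtree $\cS$ is found by dynamic programming on $\cT$. The flow decomposes into at most $|E|$ paths. On each edge, every halo is a union of at most two intervals, and $\psi$ is piecewise linear with polynomially many pieces. Thus $\nu$ has a piecewise constant density with polynomially many pieces. For each vertex $v$, the function $r\mapsto\nu(B(v,r))$ is then continuous and piecewise linear, so $r(v)$ can be computed exactly. The remaining operations are shortest-path and spanning-tree computations.

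\end{document}
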